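\documentclass{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newenvironment{proof}{\noindent{\bf Proof\ }}{\hfill$\Box$\bigskip}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\lc}{\mathrm{lc}}
\newcommand{\E}{\mathop{\mathbb{E}}\nolimits}

\begin{document}
\title{Approximating Shortest Tours of Bounded Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Dubins traveling salesman problem, in which a point robot with
turning radius at least one must visit $n$ given points of the plane along a
shortest closed path. We give a polynomial time algorithm whose tour is within a
factor $O(\log n)$ of the optimum on every input. We also prove that no constant
factor is achievable unless $\mathrm{P}=\mathrm{NP}$, and that some fixed power of
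$\log n$ is not achievable unless NP has randomized quasi-polynomial time
algorithms. The same lower bounds hold for covering points by lines and for
guarding a simple polygon.
\end{abstract}

\section{Introduction}
Suppose that a robot moves forward in the plane, cannot turn with a radius smaller
than one, and has to pass through $n$ given points before returning to its initial
position and heading. The order of the visits and the headings at the points are
free. Finding a shortest such motion is known as the {\em Dubins traveling
salesman problem}, after the description by Dubins \cite{Dub} of the shortest
paths of bounded curvature.

Le Ny, Feron and Frazzoli \cite{LFF} showed that the problem is NP-hard, and that
following the order of an optimal Euclidean tour may lose a factor $\Omega(n)$.
Savla, Frazzoli and Bullo \cite{SFB} constructed tours exceeding the Euclidean
optimum by $O(n)$, which gives an approximation ratio $O(n)$, and they treated
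random point sets. Better worst-case ratios have required the points to be well
separated. Rathinam, Sengupta and Darbha \cite{RSD} obtained a constant ratio when
all distances are at least two, and the ratio of Le Ny and Feron \cite{LF} grows
with the inverse of the smallest distance. Lee {\em et al.} \cite{Lee} gave a
constant ratio when the order of the visits is prescribed. The lack of an
approximation algorithm for the general problem was pointed out by Ahn, Cheong,
Matou\v{s}ek and Vigneron \cite{ACMV}. To our knowledge, no ratio $o(n)$ has been
proved for all inputs, and a constant ratio has not been excluded.

More is known when turns are charged for rather than constrained. Aggarwal
{\em et al.} \cite{ACKMS} minimize the total turning angle within a factor
$O(\log n)$, by greedy covering and dynamic programming. Stein and Wagner
\cite{SW} reach the same ratio for the number of bends, by covering the points
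with lines. Finding a smallest cover by lines is NP-hard \cite{MT} and APX-hard
\cite{KAR,BHN}, and guarding a simple polygon is APX-hard as well \cite{ESW,BHN}.
These results leave open whether the two covering problems admit a constant ratio.

In this paper, we show that the best ratio achievable for the Dubins traveling
salesman problem lies between two powers of $\log n$, under a standard complexity
assumption. The upper bound is $O(\log n)$. The algorithm is greedy, as in
\cite{ACKMS}, and its difficulty is to find one short path through many points.
The headings range over a continuum, each one constrains the next, and rounding
them may destroy the path. We overcome this with an idea of Boissonnat, Czyzowicz,
Devillers, Robert and Yvinec \cite{BCDRY}. To compute a convex tour of least
curvature around an obstacle, they translate an arc until its last contact with
the tour. This reduces a global question to constraints of constant size, which
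are then met by a maximal path made of arcs and segments. We translate one path
against another in the same way, and we splice the two at the contact. It follows
that if any five consecutive points of a sequence can be visited, then every
second point of the whole sequence can be visited, with no loss in curvature.

The lower bound uses different tools. We prove that covering points by lines has
no constant ratio unless $\mathrm{P}=\mathrm{NP}$, and we transfer this to tours.
Our point sets are projections of subsets of a grid of high dimension, a device
used for $\varepsilon$-nets by Alon \cite{Alon} and by Balogh and Solymosi
\cite{BS}. Consequences for tours with few bends and for the art gallery problem
are given at the end.

\section{Preliminaries}
A {\em path} is a $C^1$ plane curve whose {\em heading} $\theta$, the angle of its
tangent with the $x$-axis, is a $1$-Lipschitz function of arc length. A
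{\em configuration} is a point together with a heading. Let $S$ be a set of
$n\ge2$ points with rational coordinates. A {\em tour} of $S$ is a path which
contains $S$ and whose initial and final configurations agree. It may cross
itself. We write $\opt(S)$ for the infimum of the lengths of the tours. Since a
closed curve has total curvature at least $2\pi$, every tour has length at least
$2\pi$. Our problem is to find a tour whose length is close to $\opt(S)$.

Changing the heading costs only an additive constant.

\begin{lemma}\label{connect}
Two configurations whose points are at distance $\delta$ can be joined by a path
of length at most $\delta+15$, made of two unit arcs and a segment.
\end{lemma}

\begin{proof}
Take the unit circle tangent to each configuration on its left. The centers are at
distance at most $\delta+2$. Follow the first circle counterclockwise, then an
outer common tangent, then the second circle. The length is at most
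$\delta+2+4\pi$.
\end{proof}

A {\em horizontal track} over $[a,b]$ is a path which is the graph of a function
$f$ on $[a,b]$, is traversed from left to right, and satisfies
$|\sin\theta|\le7/8$. Its {\em profile} is $\sigma=\sin\theta$, regarded as a
function of $x$, and its {\em rise} is $f(b)-f(a)$. The derivative of $\sigma$ with
respect to $x$ equals the derivative of $\theta$ with respect to arc length.
Hence the profiles are exactly the $1$-Lipschitz functions from $[a,b]$ to
$[-7/8,7/8]$. A profile determines its track up to a vertical translation, and the
rise is
\begin{equation}\label{rise}
\int_a^b\frac{\sigma(x)}{\sqrt{1-\sigma(x)^2}}\,dx .
\end{equation}
The length of the track is at most $8(b-a)/\sqrt{15}$. {\em Vertical tracks} are
defined by exchanging the axes. We state the lemmas for horizontal tracks only.

\section{Computing Short Tours}

\subsection{The Case of Given Headings}
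When both end headings are given, one track from a given initial point lies above
all the others, and one lies below. They play the role of the maximal path of
\cite{BCDRY}. For $\alpha,\beta\in[-7/8,7/8]$, put
\begin{align*}
\sigma^+(x)&=\min\{\alpha+(x-a),\ \beta+(b-x),\ 7/8\},\\
\sigma^-(x)&=\max\{\alpha-(x-a),\ \beta-(b-x),\ -7/8\}.
\end{align*}

\begin{lemma}\label{given}
A track over $[a,b]$ with $\sigma(a)=\alpha$ and $\sigma(b)=\beta$ exists if and
only if $|\alpha-\beta|\le b-a$. In that case, the rises of these tracks form the
closed interval between the rises of $\sigma^-$ and $\sigma^+$. Each of these rises
is attained by a track made of $O(1)$ unit arcs and segments.
\end{lemma}

\begin{proof}
The condition is clearly necessary. If it holds, $\sigma^-$ and $\sigma^+$ are
profiles with end values $\alpha$ and $\beta$, and every such profile lies between
them. The integrand of (\ref{rise}) increases with $\sigma$, so every rise belongs
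to the stated interval. For $|\mu|\le7/8$, the function
$\sigma_\mu=\max\{\sigma^-,\min\{\mu,\sigma^+\}\}$ is a profile with the same end
values. It moves continuously from $\sigma^-$ to $\sigma^+$ as $\mu$ grows, so its
rise takes every value in the interval. It has $O(1)$ linear parts, of slope
$\pm1$ or $0$, and these correspond to unit arcs and segments.
\end{proof}

The rise of $\sigma_\mu$ is a semialgebraic function of $a,b,\alpha,\beta,\mu$,
since the integrand of (\ref{rise}) has the primitive $\mp\sqrt{1-\sigma^2}$ on a
part of slope $\pm1$. Up to five given points thus lie on a track if and only if
a semialgebraic system of constant size is solvable, its unknowns being the values
of the profile at the points. Such a system can be decided, and a solution in
algebraic numbers of bounded degree can be found, in time polynomial in the length
of the coordinates \cite{BPR}. The same holds for finding $\mu$. We call these
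computations {\em elementary operations}.

\subsection{The Case of Free Headings}
Headings computed separately for overlapping groups of points need not agree. The
next lemma reconciles them at the price of one point.

\begin{lemma}\label{splice}
Suppose that two tracks both pass through three points $p,q,r$ of increasing
abscissae. Then some track leaves $p$ with the heading of the first and reaches
$r$ with the heading of the second.
\end{lemma}

\begin{proof}
Let $a$ and $b$ be the abscissae of $p$ and $r$. Over $[a,b]$, the tracks are the
graphs of functions $f$ and $g$ with a common rise $h$. The difference $w=g-f$
vanishes at $a$, at $b$, and at the abscissa of $q$. Therefore its maximum
$w^+\ge0$ and its minimum $w^-\le0$ are both attained in the open interval
$(a,b)$.

Translate the second track downward until its last contact with the first, that
is, by $w^+$. The two curves now touch at an interior point, where they have the
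same heading. Follow the first track up to this point and the translated track
afterwards. The profile of this curve is continuous, and $1$-Lipschitz on both
sides of the contact. So the curve is a track. It has the required end headings,
and its rise is $h-w^+\le h$.

Translating upward gives in the same way a track with the required end headings
and rise $h-w^-\ge h$. By Lemma~\ref{given}, the rise $h$ is attained too.
\end{proof}

A sequence of points with strictly increasing abscissae is {\em locally feasible}
if every group of at most five consecutive points lies on a track.

\begin{lemma}\label{half}
If $p_1,\dots,p_t$ is locally feasible, then a single track passes through
$p_1,p_3,p_5,\dots$ It can be built with $O(t)$ elementary operations.
\end{lemma}

\begin{proof}
For each odd $i$, choose a track $T_i$ through the points $p_j$ with $|j-i|\le2$,
and assign to $p_i$ the heading of $T_i$ at that point. Both $T_i$ and $T_{i+2}$
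contain $p_i,p_{i+1},p_{i+2}$. By Lemma~\ref{splice}, a track joins $p_i$ to
$p_{i+2}$ with the assigned headings, and Lemma~\ref{given} constructs one. The
concatenation of these tracks is a track.
\end{proof}

\subsection{An Algorithm Computing Short Tours}
The algorithm covers $S$ by short tracks and then links them. For horizontal
tracks, a {\em strip} is a region $i\le x\le i+2$ with $i$ an integer. For vertical
tracks, it is a region $i\le y\le i+2$. A track contained in a strip has length
less than $5$.

\medskip
\noindent{\bf Algorithm Short Tour}

\noindent{\em Input:} A set $S$ of $n$ points.

\noindent{\em Output:} A tour of $S$ of length $O(\log n)\cdot\opt(S)$.
\begin{enumerate}
\item For every set of at most five points of $S$, decide whether it lies on a
horizontal track, and whether it lies on a vertical track.
\item $R\leftarrow S$.
\item {\bf while} $R$ is not empty {\bf do}
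\begin{enumerate}
\item Over both axes and all strips, find a longest locally feasible sequence of
points of $R$ contained in one strip.
\item Build the track of Lemma~\ref{half} for this sequence, and call it a
{\em piece}. Remove the odd-numbered points of the sequence from $R$.
\end{enumerate}
\item Order the pieces cyclically by a preorder traversal of a Euclidean minimum
spanning tree of their initial points.
\item Join the end of each piece to the beginning of the next by
Lemma~\ref{connect}, and output the resulting closed path.
\end{enumerate}

\subsubsection{The Length of the Tour}
The output is a tour of $S$ by construction. We compare it with an arbitrary tour,
of length $L$.

Cut that tour into $k=\lceil2L\rceil\le3L$ paths of length at most $1/2$. On each
of them the heading stays within $1/4$ of its value at the midpoint, hence within
$\pi/4+1/4<\pi/3$ of one of the four axis directions. Since $\sin(\pi/3)<7/8$,
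each path, reversed if necessary, is a horizontal or vertical track. It is also
contained in a strip.

In any iteration of Step~3, one of these $k$ tracks contains at least $|R|/k$
points of $R$, and these points form a locally feasible sequence. The iteration
therefore removes at least $|R|/(2k)$ points. Thus there are at most
$2k\ln n+1$ pieces.

The spanning tree of Step~4 has length at most $L$. So the closed polygon through
the initial points of the pieces has length at most $2L$. If two consecutive
initial points are at distance $\delta$, then the first piece and the path
following it have total length at most $5+(\delta+5)+15$. As $L\ge2\pi$, the output
has length at most
\[
2L+25\,(6L\ln n+1)\le(150\ln n+6)\,L .
\]

\subsubsection{The Running Time of the Algorithm}
Step~1 takes $O(n^5)$ elementary operations, and it lists all the locally feasible
sequences of at most five points. The longer ones in a given strip are the paths
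of an acyclic graph. Its nodes are the increasing quadruples of points of $R$ in
the strip, and it has an arc from $(p_1,\dots,p_4)$ to $(p_2,\dots,p_5)$ when the
five points lie on a track. A longest path is found in time linear in the size of
the graph. A point lies in at most three strips for each axis, so an iteration of
Step~3 takes $O(n^5)$ operations. There are at most $n$ iterations, and Steps~4
and~5 take $O(n^2)$ operations. We have proved our first result.

\begin{theorem}\label{upper}
For any set $S$ of $n$ points, a tour of length $O(\log n)\cdot\opt(S)$ can be
computed with $O(n^6)$ elementary operations, hence in polynomial time.
\end{theorem}

\section{The Lower Bound}
Let $\lc(P)$ be the least number of lines covering a finite planar set $P$. We
first show that this number is hard to approximate, and then return to tours.

\subsection{Hard Hypergraphs}
An {\em $m$-partite hypergraph} $H$ has disjoint vertex sets $V_1,\dots,V_m$, and
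its edges are tuples $e=(e_1,\dots,e_m)$ with $e_i\in V_i$. We assume that every
vertex lies in an edge. Let $\tau(H)$ be the least size of a {\em cover}, that is,
of a set of vertices meeting all edges.

We use the following standard consequence of the PCP theorem \cite{ALMSS} and of
parallel repetition \cite{Raz}.\footnote{Starting from the formulas of
\cite{Feige}, in which each variable occurs five times, one gets a graph that is
regular on each side. Duplicating vertices makes the two degrees equal.} For every
$\ell\ge1$, a 3SAT formula of size $\nu$ can be transformed in time $\nu^{O(\ell)}$
into a regular bipartite graph of degree $2^{O(\ell)}$, an alphabet $\Sigma$ with
$2\le|\Sigma|\le2^{O(\ell)}$, and a map $\pi_{uw}:\Sigma\to\Sigma$ for each edge
$uw$. An assignment of letters to the nodes {\em satisfies} $uw$ if $\pi_{uw}$
sends the letter of $u$ to that of $w$. If the formula is satisfiable, some
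assignment satisfies all edges. Otherwise, none satisfies more than a fraction
$2^{-\ell}$ of them.

The next lemma is the reduction of Lund and Yannakakis \cite{LY}. We repeat it to
record the number of parts and the degree.

\begin{lemma}\label{hard}
From a formula of size $\nu$ one can compute, in time $\nu^{O(\ell)}2^{2^{O(\ell)}}$,
a number $M$ and an $m$-partite hypergraph $H$ with $4\le m\le2^{O(\ell)}$ and
maximum degree $2^{2^{O(\ell)}}$, such that $\tau(H)\le M$ if the formula is
satisfiable, and $\tau(H)\ge2^{\ell/2}M/3$ otherwise.
\end{lemma}

\begin{proof}
Let $M$ be the number of nodes of the bipartite graph. Take a vertex $(x,a)$ for
each node $x$ and letter $a$. Group these vertices into $m=2|\Sigma|$ parts,
according to the letter and to the side of $x$. For each edge $uw$ and each
$B\subseteq\Sigma$, form the nonempty set
\[
\{(u,a):\pi_{uw}(a)\in B\}\cup\{(w,b):b\notin B\}.
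\]
It has at most one vertex in each part. Complete it to an edge of $H$ with new
vertices belonging to no other edge. Some smallest cover uses no new vertex.

An assignment satisfying all edges is a cover of size $M$. Conversely, consider a
cover of size $gM$ without new vertices, and let $A_x$ be the set of letters it
uses at $x$. The choice $B=A_w$ shows that $\pi_{uw}(A_u)$ meets $A_w$ for every
edge $uw$. By regularity, $|A_u|+|A_w|$ has mean $2g$. So it is at most $4g$ for at
least half of the edges, and for those $|A_u||A_w|\le4g^2$. Drawing a random letter
from each $A_x$ then satisfies an expected fraction at least $1/(8g^2)$ of the
edges. For an unsatisfiable formula, this forces $8g^2\ge2^\ell$.
\end{proof}

\subsection{From Hypergraphs to Lines}
Let $H$ be an $m$-partite hypergraph with $m\ge3$ and maximum degree $K$. In
general, its vertices and edges cannot be drawn as lines and points. We shall draw
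many copies of each, in such a way that a cover gains little by treating the
copies differently. Put
\[
d=m-1,\qquad \varepsilon=\frac1{4mK},\qquad s=(K/\varepsilon)^2 .
\]
Let $N\ge2$ be the least power of two that bounds the sizes of the parts. Identify
each $V_i$ with a subset of a vector space $G$ over $\mathbb{F}_2$ with $N$
elements.

For a finite set $Q$, a {\em cylinder intersection} on $Q^d$ is a product of $d$
functions with values in $\{0,1\}$, the $i$th of which does not depend on the $i$th
coordinate \cite{BNS}. A {\em test} is a function
\[
\Phi=\min\Big\{1,\ \frac as\,(\chi_1+\dots+\chi_s)\Big\},
\]
where $a\in\{1,\dots,K\}$ and the $\chi_j$ are cylinder intersections.
Lemma~\ref{labeling} of the appendix provides a set $Q$ with $|Q|\ge2N$ and a
{\em labeling} $c:Q^d\to G$ with two properties.
\begin{itemize}
\item[(L1)] If all coordinates but one are fixed, $c$ takes each value equally
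often.
\item[(L2)] For $z$ uniform in $Q^d$, every test $\Phi$ and every $v\in G$ satisfy
\[
\E[\Phi(z)\mid c(z)=v]\ge\E[\Phi(z)]-\varepsilon .
\]
\end{itemize}
Thus the label is hidden from observers who each miss one coordinate. Functions of
this kind serve a similar purpose in secret sharing \cite{KMS}.

Consider the $m\times m$ arrays with an empty diagonal and with entries of $Q$
elsewhere. The rows $z^1,\dots,z^m$ of such an array belong to $Q^d$. Let $P$ be the
set of arrays for which $(c(z^1),\dots,c(z^m))$ is an edge of $H$. We view an array
as a point of an $m$-dimensional grid whose coordinates are its {\em columns}. A
{\em grid line of direction $i$} is obtained by fixing all columns but the $i$th.
Row $i$ has no entry in column $i$, so $c(z^i)$ is constant along such a line. We
call it the {\em label} of the line. By (L1), the number of grid lines with a given
direction and label is
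\[
\Lambda=|Q|^{d^2}/N .
\]
Using Lemma~\ref{embed} of the appendix, we place $P$ in $\mathbb{Z}^2$ so that three
distinct points are collinear exactly when they belong to one grid line.

\begin{lemma}\label{lines}
$\Lambda\,\tau(H)/2\le\lc(P)\le\Lambda\,\tau(H)$.
\end{lemma}

\begin{proof}
For each vertex $v\in V_i$ of a cover of $H$, take all grid lines of direction $i$
and label $v$. They cover $P$, which gives the upper bound.

For the lower bound, we introduce the rows one at a time. For $0\le t\le m$, define
an $m$-partite hypergraph $H_t$ as follows.
\begin{itemize}
\item A {\em copy of a vertex} $v\in V_i$ consists of $v$ and of rows
$z^1,\dots,z^t$ whose entries in column $i$ are erased, subject only to $c(z^i)=v$
if $i\le t$.
\item A {\em copy of an edge} $e$ consists of $e$ and of rows $z^1,\dots,z^t$ with
$c(z^j)=e_j$ for all $j\le t$. Its $i$th vertex is the copy of $e_i$ obtained by
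erasing column $i$.
\end{itemize}
By (L1), the $i$th vertex of a uniformly random copy of $e$ is a uniformly random
copy of $e_i$. The {\em cost} of a set $C$ of vertices of $H_t$ is
\[
\sum_{v}\Pr[\mbox{a random copy of $v$ is in $C$}]
+\sum_{e}\Pr[\mbox{a random copy of $e$ misses $C$}],
\]
where the sums range over the vertices and the edges of $H$. Let $\tau_t$ be the
least cost. Since $H_0=H$, and a missed edge can be covered by one more vertex, we
have $\tau_0=\tau(H)$. We claim that
\begin{equation}\label{step}
\tau_t\ge\tau_{t-1}-2\varepsilon|V_t|\qquad(1\le t\le m).
\end{equation}

Write $z$ for row $t$, and $z_{-i}$ for this row with its entry in column $i$
erased. A vertex of $H_t$ in a part $i\ne t$ is a pair $(u,z_{-i})$, where $u$ is a
vertex of $H_{t-1}$ in part $i$ and $z_{-i}$ is arbitrary. A copy of $v\in V_t$ is a
pair $(w,z)$, where $w$ is a copy of $v$ in $H_{t-1}$ and $c(z)=v$.

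Let $C$ have cost $\tau_t$. For {\em every} $z\in Q^d$, let $C_z$ be the set of
vertices $u$ of $H_{t-1}$, in the parts $i\ne t$, for which $(u,z_{-i})\in C$. For a
copy $w$ of $v\in V_t$ in $H_{t-1}$, put
\[
U_w(z)=\sum_{e\,:\,e_t=v}\Pr[\mbox{a random copy of $e$ through $w$ in $H_{t-1}$
misses $C_z$}].
\]
Let $A$ be the contribution of the vertices outside $V_t$ to the first sum in the
cost of $C$. The remaining cost is a sum over $v\in V_t$ of averages over the
copies $(w,z)$ of $v$. Such a copy contributes $1$ if it is in $C$, and it
contributes $U_w(z)$, through its edges, if it is not. Hence
\begin{equation}\label{new}
\tau_t\ge A+\sum_{v\in V_t}\E_w\,\E_z\big[\min\{1,U_w(z)\}\ \big|\ c(z)=v\big].
\end{equation}
On the other hand, for each $z$, add to $C_z$ all the $w$ with $U_w(z)>1$. The
resulting set costs at least $\tau_{t-1}$ in $H_{t-1}$. Averaging over all
$z\in Q^d$ gives
\begin{equation}\label{old}
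\tau_{t-1}\le A+\sum_{v\in V_t}\E_w\,\E_z\big[\min\{1,U_w(z)\}\big].
\end{equation}

We compare the two expressions for fixed $v$ and $w$. An edge $(u_1,\dots,u_m)$ of
$H_{t-1}$ misses $C_z$ if and only if $(u_i,z_{-i})\notin C$ for all $i\ne t$. As a
function of $z$, the indicator of this event is a cylinder intersection. Thus
$U_w$ is $a$ times the mean of a random cylinder intersection, where $a\le K$ is
the degree of $v$. Draw $s$ independent samples of it, and let $\Phi$ be the test
they define. For each $z$, the mean of the samples has standard deviation at most
$1/(2\sqrt s)$. Therefore
\[
\E_\Phi\big|\Phi(z)-\min\{1,U_w(z)\}\big|\le\frac{K}{2\sqrt s}=\frac\varepsilon2 .
\]
Apply (L2) to $\Phi$ and average over the samples. The inner expectation in
(\ref{new}) is then at least the one in (\ref{old}) minus $2\varepsilon$. This
proves (\ref{step}).

The hypergraph $H$ has at most $K\tau(H)$ edges, hence at most $mK\tau(H)$
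vertices. Summing (\ref{step}) over $t$, we get
$\tau_m\ge\tau(H)-2\varepsilon mK\tau(H)=\tau(H)/2$.

In $H_m$, the copies of $v\in V_i$ are the $\Lambda$ grid lines of direction $i$ and
label $v$. The copies of the edges are the points of $P$, and each edge has
$(|Q|^d/N)^m=\Lambda(|Q|/N)^d\ge2\Lambda$ copies. Take a smallest cover of $P$ by
lines of the plane. If one of these lines contains three or more points of $P$,
they all belong to one grid line, which we put in $C$. This adds at most
$1/\Lambda$ to the cost. Any other line accounts for at most two points missing
$C$, which also add at most $1/\Lambda$. Hence $\tau_m\le\lc(P)/\Lambda$.
\end{proof}

Apply this construction to the hypergraph of Lemma~\ref{hard}. Then
$\lc(P)\le\Lambda M$ for a satisfiable formula, and
$\lc(P)\ge2^{\ell/2}\Lambda M/6$ otherwise. The set $P$ has at most $|Q|^{m^2}$
points, and it is computed from $H$ in time polynomial in this bound.

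If $\ell$ is a constant, so are $m$, $K$, $s$ and $\varepsilon$. With
Lemma~\ref{labeling}(a), the reduction is deterministic and polynomial, and its gap
is an arbitrarily large constant.

Now let $\ell=\lceil\log_2\log_2\nu\rceil$. Then $m$, $\log K$ and $\log N$ are
bounded by powers of $\log\nu$. With Lemma~\ref{labeling}(b), so are $\log|Q|$ and
$\log|P|$. The reduction runs in time $2^{(\log\nu)^{O(1)}}$ and is correct with
probability at least $9/10$. Its gap is at least $\sqrt{\log_2\nu}/6$, which exceeds
a fixed positive power of $\log|P|$ for large $\nu$.

Call a minimization problem on $n$ points {\em polylogarithmically hard} if both of
the following hold:
\begin{itemize}
\item approximating it within any constant factor is NP-hard;
\item for some $\gamma>0$, no polynomial time algorithm approximates it within
$(\log n)^\gamma$, unless
$\mathrm{NP}\subseteq\mathrm{BPTIME}(2^{(\log\nu)^{O(1)}})$.
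\end{itemize}
The preceding discussion gives the next result.

\begin{theorem}\label{linecover}
Covering $n$ points of the plane by the fewest lines is polylogarithmically hard.
\end{theorem}

\subsection{From Lines to Tours}
In a sufficiently small set, the robot can visit only collinear points in one
pass.

\begin{lemma}\label{scale}
Let $P\subset\mathbb{Z}^2$ have at least two points and diameter at most an integer
$D$. Let $S=\rho P$ with $\rho=1/(3D^3)$. Then $\lc(P)/2\le\opt(S)\le17\,\lc(P)$.
\end{lemma}

\begin{proof}
The set $S$ is covered by $\lc(P)$ segments with endpoints in $S$, and its diameter
is less than $1$. Joining these segments by Lemma~\ref{connect} gives the upper
bound.

Suppose that a path of length $h\le1$ goes from $p$ through $q$ to $r$, three
points of $S$. Its headings lie in an interval of length $h$. Hence
$|r-p|\ge h\cos(1/2)\ge h/2$, and the angle between $q-p$ and $r-q$ is at most $h$.
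Twice the area of the triangle $pqr$ is thus at most
$(\rho D)^2h\le2\rho^3D^3<\rho^2$. It is also an integer multiple of $\rho^2$, so it
is zero. Consequently, the points of $S$ on any path of length at most $1$ are
collinear. A tour of length $L$ splits into $\lceil L\rceil\le2L$ such paths, and
so $\lc(P)\le2L$.
\end{proof}

Lemma~\ref{scale} preserves the gaps of Theorem~\ref{linecover} up to a constant
factor. This yields the counterpart of Theorem~\ref{upper}.

\begin{theorem}\label{lower}
The Dubins traveling salesman problem is polylogarithmically hard. In particular,
it has no polynomial time algorithm with a constant ratio unless
$\mathrm{P}=\mathrm{NP}$.
\end{theorem}

The fewest links in a closed polygonal line through $P$ lie between $\lc(P)$ and
$2\,\lc(P)$. So the bound also applies to the problem studied in \cite{SW}.

\begin{corollary}
Finding a closed polygonal line through $n$ points with the fewest bends is
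polylogarithmically hard.
\end{corollary}

For the art gallery problem, we use the spike construction of \cite{BHN}. The
points of $P$ have distinct abscissae by Lemma~\ref{embed}. Their dual lines
therefore cross pairwise, and $\lc(P)$ is the least number of points meeting all
these lines. Take a rectangle with all the crossings in its interior, tall enough
for every line to leave through its right side. Attach to that side, along each
line, a thin triangular spike whose tip is on the line. A tip is seen only from a
narrow wedge around its line. With polynomially many bits, the spikes can be made
so thin that they are disjoint, and that three wedges meet in the polygon only if
their lines are concurrent. At least $\lc(P)$ guards are then needed to see the
tips. This number suffices, because a guard in the rectangle sees the rectangle
and the spikes of all the lines on which it stands.

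\begin{corollary}
Guarding a simple polygon with $n$ vertices by the fewest guards, placed anywhere
in the polygon, is polylogarithmically hard.
\end{corollary}

\section{Conclusions}
Shortest tours of bounded curvature can be approximated within a logarithmic
factor, however closely the points are packed, and not within a constant factor
unless $\mathrm{P}=\mathrm{NP}$. The algorithm rests on the fact that two paths
with three common points can be spliced after a translation. That argument uses
the order of the ordinates, and we do not know a substitute for it in three
dimensions.

Our two bounds do not match. The exponent $\gamma$ depends on the constants of
parallel repetition and is small, while the algorithm has exponent $1$. By
Lemma~\ref{scale}, a ratio $o(\log n)$ for tours would give a ratio $o(\log n)$ for
covering points by lines. The exact order of the best ratio remains open for both
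problems.

\appendix
\section{Technical Lemmas}
We prove here the two auxiliary results of Section~4.2, with the notation of that
section.

\begin{lemma}\label{labeling}
A set $Q$ with $|Q|\ge2N$ and a labeling satisfying (L1) and (L2) can be computed
in time polynomial in $|Q|^d$, in either of the following ways:
\begin{itemize}
\item[(a)] deterministically, with $|Q|$ polynomial in $N$ when $d$, $K$, $s$ and
$\varepsilon$ are fixed;
\item[(b)] with success probability at least $9/10$, with $|Q|$ polynomial in $N$,
$d$, $K$, $s$ and $1/\varepsilon$.
\end{itemize}
\end{lemma}

\begin{proof}
It suffices to find a set $X$ with $|X|\ge2$ and a map $c_0:X^d\to G$ such that,
for every test $\Phi$ on $X^d$ and every $v\in G$,
\begin{equation}\label{disc}
\big|\E_x\big[(N\cdot\mathbf{1}_{c_0(x)=v}-1)\,\Phi(x)\big]\big|\le\varepsilon .
\end{equation}
Indeed, put $Q=X\times G$ and
$c((x_1,y_1),\dots,(x_d,y_d))=c_0(x)+y_1+\dots+y_d$. Property (L1) is immediate. A
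test on $Q^d$ becomes a test on $X^d$ when $y$ is fixed. Averaging over $y$ shows
that $c$ also satisfies (\ref{disc}). Since $\Pr[c=v]=1/N$, this gives (L2).

(a) Let $X$ be the smallest field of characteristic two with
$|X|\ge d\,(3^sN/\varepsilon)^{2^d}$. Let $\psi:X\to G$ be linear and onto, and put
$c_0(x)=\psi(x_1x_2\cdots x_d)$. The function $N\cdot\mathbf{1}_{c_0=v}-1$ is a sum
of $N-1$ terms $\pm\omega(x_1\cdots x_d)$, each $\omega$ being a nontrivial additive
character of $X$. We use the inequality of Babai, Nisan and Szegedy
\cite{BNS,Raz2}, which follows from $d$ applications of the Cauchy--Schwarz
inequality: for $F:X^d\to\{-1,1\}$ and a cylinder intersection $\chi$,
\[
|\E[F\chi]|^{2^d}\le\E_{x^0,x^1\in X^d}\prod_{\eta\in\{0,1\}^d}
F(x_1^{\eta_1},\dots,x_d^{\eta_d}).
\]
For $F=\omega(x_1\cdots x_d)$, the product equals
$\omega\big(\prod_i(x_i^0+x_i^1)\big)$. Its mean over the last coordinate is zero
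unless $x_i^0=x_i^1$ for some $i<d$. The right side is thus at most $d/|X|$, and
$|\E[F\chi]|\le\varepsilon/(3^sN)$.

A test is a function of $\chi_1,\dots,\chi_s$ with values in $[0,1]$. Expand it in
products of factors $\chi_j$ and $1-\chi_j$, and multiply out. Products of cylinder
intersections are cylinder intersections. So the test is a linear combination of
cylinder intersections whose coefficients have total absolute value at most $3^s$.
This proves (\ref{disc}).

(b) Let $|X|=\lceil N^2\varepsilon^{-2}(sd+K+N)\rceil$, and choose the values of
$c_0$ uniformly and independently. For fixed $\Phi$ and $v$, the expectation in
(\ref{disc}) is an average of $|X|^d$ independent centered variables, each ranging
in an interval of length at most $N$. By Hoeffding's inequality, (\ref{disc}) fails
with probability at most $2\exp(-2(sd+K+N)|X|^{d-1})$. There are at most
$NK\,2^{sd|X|^{d-1}}$ pairs $(\Phi,v)$. The total failure probability is at most
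$2NKe^{-2(K+N)}<1/10$.
\end{proof}

\begin{lemma}\label{embed}
Let $T$ be a finite set and $P\subseteq T^m$. In polynomial time, $P$ can be mapped
to points of $\mathbb{Z}^2$ with distinct abscissae, so that three distinct
elements have collinear images if and only if they belong to one grid line.
\end{lemma}

\begin{proof}
Introduce a variable $a_{i,t}$ for each $i\le m$ and $t\in T$. For $Z\in P$, put
$\hat Z=(a_{1,Z_1},\dots,a_{m,Z_m})$, and map $Z$ to the point
$\sum_ia_{i,Z_i}\cdot(1,i)$. A grid line of direction $i$ is mapped into a line of
slope $i$. The abscissae of two distinct elements differ by a nonzero polynomial.

Let $Z,Z',Z''$ be distinct. The determinant expressing that their images are
collinear is $\sum_{i<j}(j-i)\Delta_{ij}$, where the $\Delta_{ij}$ are the
$2\times2$ minors of the vectors $\hat Z'-\hat Z$ and $\hat Z''-\hat Z$. Suppose
that it is the zero polynomial. Distinct minors share no monomial, so they all
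vanish, and $\hat Z,\hat Z',\hat Z''$ are collinear for all values of the
variables.

Choose $i$ with $Z_i\ne Z'_i$. Set $a_{i,Z_i}=0$ and $a_{i,t}=1$ for $t\ne Z_i$, and
give distinct values to the remaining variables. The $i$th coordinate is injective
on the line $\hat Z\hat Z'$, so $\hat Z''$ coincides with $\hat Z$ or $\hat Z'$.
Thus two of the three elements differ only in coordinate $i$. Now give distinct
values to all the variables. The line through these two is parallel to the $i$th
axis and contains the third. Hence $Z,Z',Z''$ belong to one grid line.

It remains to avoid the zeros of at most $|P|^3$ nonzero polynomials, each of
degree at most one in every variable. Fix the variables one after another. At each
step, at most one value turns a given polynomial into the zero polynomial. So a
suitable value can be found in $\{0,\dots,|P|^3\}$.
\end{proof}

\end{document}
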